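\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\overline{\mathbb{E}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lip}{Lip}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
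\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Generic conservative endomorphisms]{Non-uniform hyperbolicity is open and dense among conservative endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on any closed manifold, a $C^1$ open and dense set of volume preserving non-invertible local diffeomorphisms has distinct, nonzero Lyapunov exponents almost everywhere, and that the integrated exponents are continuous on this set. No dominated splitting is involved. The mechanism is a finite-time condition on averages over preimages which extends Andersson's collective expansion. We also show that, $C^\infty$ generically, the preimages of every point equidistribute and collective expansion is equivalent to positivity of the exponents.
\end{abstract}

\maketitle

\section{Introduction}

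This paper addresses two questions about conservative endomorphisms. The first is whether non-uniform hyperbolicity is typical among them, or is confined to specially constructed families. The second is whether collective expansion, the criterion introduced by Andersson \cite{And26}, accounts for the typical endomorphism with positive Lyapunov exponents.

For diffeomorphisms the first question has a negative answer in the $C^1$ topology. By the theorems of Bochi and Bochi--Viana \cite{Boc02,BV05}, a generic conservative diffeomorphism has only zero exponents along almost every orbit that carries no dominated splitting. We show that for non-invertible maps the answer is positive, on every manifold and with or without domination.

Let $M$ be a closed connected Riemannian manifold of dimension $d\geq2$, with normalized volume $m$. We write $\cE^k$ for the space of non-invertible $C^k$ local diffeomorphisms of $M$ that preserve $m$, with the $C^k$ topology, and $Jf=|\det Df|$. Invariance of $m$ means that the weights $1/Jf(y)$, $y\in f^{-1}(x)$, add up to one. The Lyapunov exponents are denoted by $\lambda_1(x,f)\leq\dots\leq\lambda_d(x,f)$, and their integrals with respect to $m$ by $\Lambda_1(f)\leq\dots\leq\Lambda_d(f)$.

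Let $F=(F_1\subset\dots\subset F_d)$ be a complete flag in $T_xM$, and put $F_0=\{0\}$. For $y\in f^{-n}(x)$ let $F^y=Df^n(y)^{-1}F$, and set
\[
\Sigma^n_k(x,F)=\sum_{y\in f^{-n}(x)}
\frac{\log\|Df^n(y):F^y_k/F^y_{k-1}\to F_k/F_{k-1}\|}{Jf^n(y)} .
\]
We call $f$ \emph{collectively hyperbolic} if there is $n$ such that, for every $(x,F)$,
\begin{equation}\label{eq:gaps}
\Sigma^n_1(x,F)<\Sigma^n_2(x,F)<\dots<\Sigma^n_d(x,F)
\end{equation}
and none of these numbers is zero.

\begin{theorem}\label{thm:main}
The collectively hyperbolic maps form an open and dense subset of $\cE^1$. The functions $\Lambda_1,\dots,\Lambda_d$ are continuous on this set. Each of its elements has a neighborhood, and constants $c>0$ and $0\leq i<d$, such that for every $g$ in the neighborhood and almost every $x$,
\[
\lambda_k(x,g)\leq-c\quad(k\leq i),\qquad \lambda_k(x,g)\geq c\quad(k>i),
\]
and $\lambda_{k+1}(x,g)-\lambda_k(x,g)\geq c$ for all $k<d$.
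\end{theorem}

Andersson, Carrasco and Saghin asked whether the integrated exponents are continuous on an open and dense set of $C^1$ area preserving endomorphisms of a surface \cite[Question 4]{ACS}. Theorem~\ref{thm:main} shows that they are, in every dimension.

We turn to the second question. Following \cite{And26}, $f$ is \emph{collectively expanding} if, for some $n$, the function
\[
x\mapsto\sum_{y\in f^{-n}(x)}\frac{\log\m(Df^n(y))}{Jf^n(y)}
\]
is positive everywhere. Here $\m$ is the conorm.

\begin{theorem}\label{thm:equi}
For $f$ in a residual subset of $\cE^\infty$, and also for $f$ in a residual subset of $\cE^1$, every continuous function $\phi$ satisfies
\begin{equation}\label{eq:equi}
\sum_{y\in f^{-n}(x)}\frac{\phi(y)}{Jf^n(y)}\longrightarrow\int\phi\,dm
\quad\text{uniformly in }x.
\end{equation}
A map with this property is collectively expanding if and only if $\Lambda_1(f)>0$.
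\end{theorem}

Both proofs pass through the following statement.

\begin{theorem}\label{thm:mixing}
There is an open and dense subset of $\cE^1$, whose intersection with $\cE^\infty$ is $C^\infty$ dense, in which every $C^2$ map is exact and mixes Lipschitz observables exponentially fast.
\end{theorem}

Together these results give a dichotomy.

\begin{corollary}\label{cor:dichotomy}
On an open and dense subset of $\cE^1$, every map is either collectively expanding or has a negative exponent almost everywhere. Every $C^2$ map in this set is stably ergodic, with simple spectrum and no zero exponent. Moreover, collectively expanding maps are $C^\infty$ dense in the open set $\{f\in\cE^\infty:\Lambda_1(f)>0\}$.
\end{corollary}

Here stably ergodic means that all $C^2$ maps in a $C^1$ neighborhood are ergodic. By \cite[Theorem 1.1]{And26}, each homotopy class of non-invertible maps of $\mathbb T^d$ with nonzero degree contains smooth conservative maps with $\Lambda_1>0$ and $\Lambda_d-\Lambda_1$ as small as we like. Both conditions are open, so such maps can be taken collectively expanding. This was left open in \cite{And26}.

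\begin{remark}
The density in Theorem~\ref{thm:main} is proved only in the $C^1$ topology, although the approximating maps can be taken smooth. We do not know whether it holds in the $C^k$ topology for $k\geq2$.
\end{remark}

\medskip

Robustly non-uniformly hyperbolic endomorphisms without dominated splitting were discovered on $\mathbb T^2$ in \cite{ACS}; see also \cite{Jan23}. The open set studied in \cite{ACS} is, in our notation, the set where $\Sigma_1^n<0$ for some $n$. Continuity of the exponents is proved there on a somewhat larger open set, in line with a result of Viana and Yang for cocycles \cite{VY19}. Collective expansion is the opposite condition $\Sigma^n_1>0$ (Lemma~\ref{lem:drift}). These works construct open sets by large deformations of linear maps. On surfaces, Theorem~\ref{thm:main} implies that the two conditions together cover a dense set.

For diffeomorphisms, zero exponents can be removed by a local perturbation when there is domination, as Shub--Wilkinson and Baraviera--Bonatti showed \cite{SW00,BB03}. Generic positive entropy forces domination \cite{ACW16}. Conditions like \eqref{eq:gaps} come instead from random dynamics, where they are known as uniform expansion and uniform gaps \cite{DK07,DD25,DDZ26,BEFR26}. For random walks they are hypotheses in results on ergodicity and equidistribution \cite{DDZ26,BZ26,BEFR26}.

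The condition $\Sigma^n_d>0$ is the conservative case of Tsujii's virtual expansion \cite{Tsu23}. He proved that it makes the transfer operator quasi-compact, and suggested that it should be generic. We need its density as a step, and prove it in Section~\ref{sec:gaps}.

Our proof uses the fact that a random backward orbit of \emph{any} point is unlikely to visit a small ball twice. A single perturbation made of many small independent pieces therefore looks, along backward orbits, like noise that is resampled at each step (Section~\ref{sec:random}). The idea of testing a random perturbation against many inverse branches at once goes back to Tsujii's transversality arguments \cite{Tsu05}. Noise separates the exponents (Section~\ref{sec:gaps}).

Removing zero exponents is a different matter, since noise can push an exponent either way. We show that a locally constant exponent would produce a null Lagrangian on $\SL(d,\R)$, in the sense of nonlinear elasticity \cite{Bal77}. We then rule this out using the center of the enveloping algebra (Section~\ref{sec:zero}). Finally, the equidistribution proved in Section~\ref{sec:ergodic} turns information on integrated exponents into inequalities valid at every point.

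\section{Flags and backward orbits}\label{sec:flags}

The letters $C$, $c$ and $\theta$ denote positive constants, with $\theta<1$, whose values may change from line to line.

\subsection{Linear algebra}
Let $A$ be an isomorphism between $d$-dimensional Euclidean spaces, and let $F$ be a complete flag in its domain. Define $\sigma(A,F)\in\R^d$ and $s(A)\in\R^d$ as follows. The number $e^{-\sigma_k}$ is the norm of the induced map $F_k/F_{k-1}\to AF_k/AF_{k-1}$, and $e^{-s_1}\geq\dots\geq e^{-s_d}$ are the singular values of $A$. The signs are chosen because $A$ will be the derivative of an inverse branch. We have
\begin{equation}\label{eq:cocycle}
\sigma(A'A,F)=\sigma(A',AF)+\sigma(A,F).
\end{equation}
If $dF$ is the rotation invariant probability on flags, then
\begin{equation}\label{eq:average}
\int e^{c_0|\sigma(A,F)-s(A)|}\,dF\leq C_0,
\end{equation}
with $c_0,C_0$ depending only on $d$. Indeed, let $v$ be a unit $k$-vector representing $F_k$, and let $v_0$ be a unit decomposable $k$-vector most expanded by $\wedge^kA$. Then $\exp\sum_{i\leq k}(s_i-\sigma_i)=\|\wedge^kAv\|/\|\wedge^kA\|$ lies between $|\langle v,v_0\rangle|$ and $1$, and a small negative power of $|\langle v,v_0\rangle|$ is integrable.

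\subsection{The backward chain}
Let $f\in\cE^1$. Every point has at least two preimages, so
\[
\kappa:=\max 1/Jf<1 .
\]
The \emph{backward chain} moves from $x_{j-1}$ to $x_j\in f^{-1}(x_{j-1})$ with probability $1/Jf(x_j)$. Its transition operator is the transfer operator $\cL=\cL_f$, and $m$ is stationary. Put $A_n=Df^n(x_n)^{-1}:T_{x_0}M\to T_{x_n}M$.

Let $Z$ be the bundle of complete flags in $TM$. It is a compact connected manifold, and we give it the measure $\mu=dm\,dF$. Starting from $z=(x,F)$, the points $z_n=(x_n,A_nF)$ form a Markov chain on $Z$, and
\[
\Sigma^n(z)=\E_z\,\sigma(A_n,F),\qquad
\Sigma^{n+l}(z)=\Sigma^n(z)+\E_z\Sigma^l(z_n).
\]
We write $\Sigma^n_f$ when the map must be specified. For fixed $n$, this is a continuous function on $Z$ that depends continuously on $f\in\cE^1$.

\begin{lemma}\label{lem:drift}
Let $\beta\in\R^d$ and $a>0$, and suppose that $\beta\cdot\Sigma_f^n\geq an$ on $Z$ for some $n$.
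\begin{enumerate}
\item We have $\beta\cdot\lambda(x,f)\geq a$ for almost every $x$.
\item For every small $t>0$ there are $C,\theta$ such that, for all maps in a neighborhood of $f$, all $z$ and all $j$,
\[
\E_z\,e^{-t\beta\cdot\sigma(A_j,F)}\leq C\theta^j .
\]
\end{enumerate}
Moreover, a map is collectively expanding if and only if $\Sigma_1^n>0$ on $Z$ for some $n$.
\end{lemma}

\begin{proof}
We have $\beta\cdot\Sigma^{jn}\geq ajn$ for all $j$. If $I=f^{-1}(I)$, then by \eqref{eq:average},
\begin{align*}
\int_I\beta\cdot s\bigl(Df^{jn}(y)^{-1}\bigr)\,dm(y)
&=\int_I\E_x\,\beta\cdot s(A_{jn})\,dm(x)\\
&\geq ajn\,m(I)-C .
\end{align*}
Hence $\int_I\beta\cdot\lambda\,dm\geq a\,m(I)$, and taking $I=\{\beta\cdot\lambda<a\}$ gives (1).

For (2), the inequality $e^{-u}\leq1-u+u^2$ for $|u|\leq1$ gives $\E_ze^{-t\beta\cdot\sigma(A_n,F)}\leq1-tan/2$ for small $t$ and all nearby maps. Now iterate, using \eqref{eq:cocycle} and the Markov property.

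Finally, $s_1(A_n)=\log\m(Df^n(x_n))$ and $\sigma_1\geq s_1$, so collective expansion implies $\Sigma^n_1>0$. Conversely, if $\Sigma^n_1\geq an$, then $\E_xs_1(A_{jn})\geq ajn-C$ by \eqref{eq:average}.
\end{proof}

\subsection{Collective gaps}
Let $\cG\subset\cE^1$ be the open set of maps that satisfy \eqref{eq:gaps} for some $n$. The next lemma adapts familiar contraction properties of random matrix products \cite{BL85}. What matters here is that the constants are uniform on $C^1$ neighborhoods.

\begin{lemma}\label{lem:gaps}
Every $f\in\cG$ has a neighborhood $\cV$ and constants $C,\theta$ such that the following hold for all $g\in\cV$, all $n$, all $x$, and all flags $F,F'$ at $x$.
\begin{enumerate}
\item $\E_x|\sigma(A_n,F)-s(A_n)|\leq C$.
\item $\E_x\dist(A_nF,A_nF')\leq C\theta^n$.
\item $|\int\E_xs(A_n)\,dm(x)-n\Lambda(g)|\leq C$.
\end{enumerate}
In particular, $\Lambda$ is continuous on $\cG$.
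\end{lemma}

\begin{proof}
Put
\[
W=1+\sum_{j\geq0}\sum_{a<b}e^{(\sigma_a-\sigma_b)(A_j,F)} .
\]
By Lemma~\ref{lem:drift}(2), $\E_zW^t\leq C$ for some $0<t\leq1$, uniformly near $f$.

Use orthonormal bases adapted to the flags $A_jF$. The $j$-th step is then an upper triangular matrix $D'_jV_j$, with $D'_j$ diagonal and $V_j$ unipotent and bounded. Let $D_n=D'_n\cdots D'_1$. Its entries have moduli $e^{-\sigma_k(A_n,F)}$, and
\[
A_n=D_nU_n,\qquad U_n=(D_{n-1}^{-1}V_nD_{n-1})\cdots(D_0^{-1}V_1D_0),
\]
where $D_0=I$. For $a<b$, the $(a,b)$ entry of $D_j^{-1}V_{j+1}D_j$ is at most $Ce^{(\sigma_a-\sigma_b)(A_j,F)}$. A product of $d$ strictly upper triangular matrices vanishes, so $\|U_n^{\pm1}\|\leq CW^{d-1}$.

The vector $s(D_n)$ is the increasing rearrangement of $\sigma(A_n,F)$. Each of its entries is within $\log W$ of the corresponding entry of $\sigma(A_n,F)$, since $\sigma_a-\sigma_b\leq\log W$ for $a<b$. Hence
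\begin{equation}\label{eq:W}
|\sigma(A_n,F)-s(A_n)|\leq C(1+\log W),
\end{equation}
which gives (1).

The second singular value of $\wedge^kA_n$ is $e^{s_k-s_{k+1}}\|\wedge^kA_n\|$. By \eqref{eq:W}, the angle between $A_nF_k$ and the image of the most expanded direction of $\wedge^kA_n$ is therefore at most $CW^Ce^{(\sigma_k-\sigma_{k+1})(A_n,F)}$. A small power of this quantity has expectation at most $C\theta^n$, by Lemma~\ref{lem:drift}(2) and the Cauchy--Schwarz inequality. The same holds for $F'$. Angles are bounded, so (2) follows.

Let $a_n=\int\E_xs(A_n)\,dm=\int s((Dg^n)^{-1})\,dm$. By (1), the additivity of $\Sigma$ and the stationarity of $m$, we have $|a_{n+l}-a_n-a_l|\leq C$. Since $a_n/n\to\Lambda(g)$, this proves (3). Each $a_n$ is continuous in $g$, so $\Lambda$ is a locally uniform limit of continuous functions.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $f\in\cG$.
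\begin{enumerate}
\item There is a continuous function $H$ such that
\[
|\Sigma^n(x,F')-\Sigma^n(x,F)-H(x,F',F)|\leq C\theta^n .
\]
\item There is a probability $\nu$ on $Z$, projecting to $m$, with the following property. If the law of $z_0$ projects to $m$, then the law of $z_n$ is within $C\theta^n$ of $\nu$ in the Wasserstein distance.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Sigma^{n+1}(z)-\Sigma^n(z)=\E_z\Sigma^1(z_n)$, and $\Sigma^1$ is uniformly Lipschitz in the flag. So (1) follows from Lemma~\ref{lem:gaps}(2).

Two initial laws projecting to $m$ can be coupled over the same base point. After $n$ steps they are within $C\theta^n$ of each other. Applying this to an initial law and to its image after $j$ steps shows that the laws of $z_n$ form a Cauchy sequence, and (2) follows.
\end{proof}

\section{Random perturbations}\label{sec:random}

\subsection{Returns are unlikely}
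Non-invertibility enters through the following estimate.

\begin{lemma}\label{lem:returns}
Every $f\in\cE^1$ has a neighborhood and constants $c,\alpha>0$ with the following property. Let $L\geq1$, let $r$ be small in terms of $L$, and put $b=\lfloor c\log(1/r)\rfloor$. Then, for all maps in the neighborhood, all $x$ and all $t\geq b$,
\[
\bP_x\bigl(\dist(x_t,w)\leq Lr\bigr)\leq r^\alpha .
\]
Here $w$ is either a given point, or $w=x_{t'}$ for a given $t'<t$.
\end{lemma}

\begin{proof}
For $g$ near $f$, distinct preimages of a point are at distance at least some $\rho>0$, the weights are at most some $\kappa'<1$, and $\Lip(g)\leq e^{1/(2c)}$ for some $c>0$.

Suppose that $\dist(x_t,w)\leq Lr$. Then $\dist(x_{t-j},g^jw)\leq Lr^{1/2}<\rho/2$ for $0\leq j<b$. In both cases, $g^jw$ is determined by the chain up to time $t-j-1$. At most one preimage of $x_{t-j-1}$ lies within $\rho/2$ of it. So each of $b$ consecutive steps is prescribed, and the probability is at most $(\kappa')^b$.
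\end{proof}

\subsection{The perturbations}
Let $B$ be the open unit ball of $\R^d$, and let $\Aff$ be the unimodular group of affine maps with determinant one. For $a\in\Aff$ near the identity there is a volume preserving diffeomorphism $\eta_a$, supported in $B$ and depending smoothly on $a$, such that
\[
\eta_{\id}=\id,\qquad\eta_a=a\text{ on }\tfrac12B .
\]
To construct it, view $\log a$ as a divergence free vector field, that is, as an exact $(d-1)$-form. Multiply a primitive by a cutoff equal to one on $\frac34B$, and take the time-one map of the resulting field.

By \cite{Mos65}, $M$ is covered by finitely many charts that send $m$ to Lebesgue measure. For small $r$, choose a maximal $cr$-separated set $\{c_i\}$. Let $\psi_i$ be one of these charts that contains a ball of fixed size about $c_i$, centered at $c_i$ and dilated by $1/r$. If the constant $c$ is small, the sets $\psi_i^{-1}(\frac14B)$ cover $M$. The sets $\psi_i^{-1}(B)$ can be divided into a bounded number of families of disjoint sets.

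Let $W_\epsilon$ be the ball of radius $\epsilon$ about the identity in $\Aff$, where $\epsilon\leq\epsilon_0$ and $\epsilon_0$ is small. Let $\omega=(\omega_i)$ have independent entries, distributed by normalized Haar measure on $W_\epsilon$. Define $h_\omega$ as the composition of the maps $\psi_i^{-1}\eta_{\omega_i}\psi_i$, taken one family after another. Then $h_\omega$ preserves $m$, and
\begin{equation}\label{eq:size}
\dist_{C^j}(h_\omega,\id)\leq C_j\,\epsilon\, r^{1-j}\qquad(j\geq0).
\end{equation}
The germ of $h_\omega$ at $y$ depends only on the $\omega_i$ with $\dist(c_i,y)<Lr$, for a constant $L$.

Fix $f\in\cE^\infty$ and put $f_\omega=f\circ h_\omega^{-1}$. A step of the backward chain of $f_\omega$ chooses $y_t\in f^{-1}(x_{t-1})$ with probability $1/Jf(y_t)$ and sets $x_t=h_\omega(y_t)$. We also consider the \emph{resampled chain}, which uses an independent copy of $\omega$ at each step. Its expectation is written $\bE$.

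Given $y$, choose $i$ with $y\in\psi_i^{-1}(\frac14B)$ and fix all $\omega_j$ with $j\neq i$. Since $\epsilon_0$ is small, near $y$ we have
\begin{equation}\label{eq:affine}
h_\omega=h''\circ(\psi_i^{-1}\omega_i\psi_i)\circ h',
\end{equation}
where $h'$ and $h''$ do not depend on $\omega_i$. The group $\Aff$ acts transitively on the flag bundle of $\R^d$, so its orbit maps are submersions. Therefore, for the resampled chain started at any point of $Z$,
\begin{equation}\label{eq:density}
\text{the law of $z_1$ is at most $R\mu$,}\qquad R=C(\epsilon r)^{-\dim Z}.
\end{equation}

\subsection{One perturbation imitates noise}
For the rest of this section, and whenever we apply it, we take
\[
n=\lceil\log^2r\rceil,\qquad N=n+b,
\]
with $b$ as in Lemma~\ref{lem:returns}.

\begin{proposition}\label{prop:quench}
Let $\delta>0$ and $\beta\in\R^d$, and let $\phi:M\to\R$ be Lipschitz. With probability tending to one as $r\to0$, uniformly in $\epsilon\leq\epsilon_0$,
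\begin{align*}
\inf_z\beta\cdot\Sigma^N_{f_\omega}(z)&\geq\inf_z\bE_z\,\beta\cdot\sigma(A_n,F)-\delta n,\\
\inf_x\cL^N_{f_\omega}\phi(x)&\geq\inf_z\bE_z\,\phi(x_n)-\delta .
\end{align*}
\end{proposition}

\begin{proof}
Let $\Phi$ be either $\frac1n\beta\cdot\sigma(A_n,F)$ or $\phi(x_n)$. It is a function of a path of length $n$, bounded independently of $r$. Put $\iota=\inf_z\bE_z\Phi$. Let $G_\omega(z)$ be the expected value of $\Phi$ on the last $n$ steps of a path of length $N$ for $f_\omega$, started at $z$. Since $b=o(n)$, it suffices to show that $\inf G_\omega\geq\iota-5\delta$ with probability tending to one, for every $\delta>0$.

Fix $z$ and let $Q=\lceil r^{-\alpha/2}\rceil$. Choose $\omega$, and then run $Q$ independent paths of length $N$ for $f_\omega$ from $z$, one after another. Let $\Phi_j$ be the value of $\Phi$ on the last $n$ steps of the $j$-th path. We reveal $\omega_i$ only when some chosen preimage $y_t$ comes within $Lr$ of $c_i$. Let $\mathcal F_j$ record the first $j$ paths and the entries they reveal.

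Call a step a \emph{repeat} if its point $y_t$ is within $2Lr$ of a preimage chosen earlier, on the same path or on a previous one. A step that is not a repeat uses only entries of $\omega$ that are independent of everything revealed so far. So, given $\mathcal F_{j-1}$ and the first $b$ steps of the $j$-th path, the last $n$ steps can be coupled with a resampled path so that the two agree until the first repeat.

By Lemma~\ref{lem:returns}, conditionally on $\omega$ and on the previous paths, a repeat occurs in these $n$ steps with probability at most $nNQr^\alpha$. This tends to zero. Hence $\E(\Phi_j\mid\mathcal F_{j-1})\geq\iota-\delta$ for small $r$, and Azuma's inequality gives
\[
\bP\Bigl(\frac1Q\sum_j\Phi_j<\iota-2\delta\Bigr)\leq e^{-cQ}.
\]
Given $\omega$, the $\Phi_j$ are independent with mean $G_\omega(z)$. If $G_\omega(z)<\iota-3\delta$, the event above has conditional probability at least $1/2$, by Chebyshev's inequality. Thus
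\[
\bP\bigl(G_\omega(z)<\iota-3\delta\bigr)\leq2e^{-cQ}.
\]

By \eqref{eq:size}, the action of an inverse branch on $Z$, the logarithm of its weight and the one-step cocycle are all locally $C/r$-Lipschitz. So $\Lip(G_\omega)\leq(C/r)^{N}$. It is therefore enough to control $G_\omega$ on a net with $\exp(C\log^3(1/r))$ points. This number is $o(e^{cQ})$, and a union bound finishes the proof.
\end{proof}

\section{Separating Lyapunov exponents}\label{sec:gaps}

\subsection{Density of collective gaps}
It is known that absolutely continuous noise separates the singular values of arbitrary matrix products \cite{AFGQ,BDQ}. In our setting the noise also moves the base point, so we give a direct proof. It follows Furstenberg's argument with unitary representations \cite{Fur63}.

\begin{proposition}\label{prop:gaps}
Every $f\in\cE^\infty$ is a $C^1$ limit of maps in $\cG$.
\end{proposition}

\begin{proof}
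Fix $\epsilon$ and $k<d$. By a \emph{circle} we mean a subset $S\subset Z$ obtained by fixing the base point and all $F_j$ with $j\neq k$. We give it normalized arc length. A linear isomorphism $A$ maps $S$ onto a circle, with derivative of modulus $e^{(\sigma_k-\sigma_{k+1})(A,F)}$. Hence
\[
\pi(A)\varphi(F)=e^{(\sigma_k-\sigma_{k+1})(A,F)/2}\varphi(AF)
\]
defines an isometry from $L^2(AS)$ onto $L^2(S)$, and $\pi(A'A)=\pi(A)\pi(A')$. For bounded functions $\varphi$ on $Z$, put
\[
T\varphi(z)=\bE_z\bigl[e^{(\sigma_k-\sigma_{k+1})(A_1,F)/2}\varphi(z_1)\bigr],
\qquad
\|\varphi\|_*=\sup_S\|\varphi\|_{L^2(S)} .
\]
We claim that $\|T\varphi\|_*\leq\theta\|\varphi\|_*$, where $\theta<1$ depends on $\epsilon$ but not on $r$.

Fix $S$. By convexity we may condition on the preimage $y$ and on all entries of $\omega$ except the entry $\omega_i$ in \eqref{eq:affine}. Let $S'$ be the image of $S$ under $A'=Dh'(y)Df(y)^{-1}$, seen in the chart $\psi_i$. Choose an orthonormal basis $e_1,\dots,e_d$ of $\R^d$ adapted to a flag in $S'$. Let $u_1,u_2\in\Aff$ fix the base point of $S'$ and have as linear parts the transvections
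\[
I+\tau\, e_k\otimes e_{k+1}^*,\qquad I+\tau\, e_{k+1}\otimes e_k^* .
\]
They preserve $S'$. We choose $\tau>0$, depending only on $\epsilon$, so that $W_{\epsilon/2}u_j\subset W_\epsilon$ for $j=1,2$.

The operator $P=\frac13(1+\pi(u_1)+\pi(u_2))$ on $L^2(S')$ has a norm $\theta_0$ that depends only on $\tau$. Indeed, a change of Euclidean structure conjugates it by an isometry. Moreover $\theta_0<1$. Otherwise there would be unit vectors $\varphi_l$ with $\|\pi(u_j)\varphi_l-\varphi_l\|\to0$ for $j=1,2$, and a weak limit of $|\varphi_l|^2$ would be a probability on $S'$ invariant under both $u_1$ and $u_2$. But each $u_j$ preserves only the point mass at its fixed line, and the two fixed lines differ.

Let $p$ be the ratio of the Haar measures of $W_{\epsilon/2}$ and $W_\epsilon$. The law of $\omega_i$ dominates $p$ times the law of $au$, where $a$ is uniform in $W_{\epsilon/2}$ and $u$ is independent and uniform in $\{\id,u_1,u_2\}$. For fixed $a$, averaging over $u$ gives an operator of the form $\pi(A')P\pi(A'')$. The remaining part of the law contributes an average of isometries. This proves the claim, with $\theta=1-p(1-\theta_0)$.

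The measure $\mu$ is an average of the arc length measures of circles. So \eqref{eq:density} gives
\[
\bE_z\,e^{(\sigma_k-\sigma_{k+1})(A_n,F)/2}=T^n1(z)
\leq CR\int T^{n-1}1\,d\mu\leq CR\theta^{n-1}.
\]
Since $\log R=O(\log(1/r))=o(n)$, Jensen's inequality yields
\[
\bE_z(\sigma_{k+1}-\sigma_k)(A_n,F)\geq n\log(1/\theta)
\]
for small $r$. Apply Proposition~\ref{prop:quench} for each $k<d$. We obtain $\omega$ with $f_\omega\in\cG$. By \eqref{eq:size}, $f_\omega$ is within $C\epsilon$ of $f$ in the $C^1$ distance.
\end{proof}

\subsection{Density of virtual expansion}
Let $\cX\subset\cE^1$ be the open set of maps with $\Sigma^n_d>0$ on $Z$ for some $n$. If $\xi$ is a unit covector with kernel $F_{d-1}$, then $\sigma_d(A_n,F)=\log\|Df^n(x_n)^*\xi\|$. By Lemma~\ref{lem:drift}(2), each $f\in\cX$ therefore has $\gamma\in(0,\frac12)$ and $C,\theta$ such that
\begin{equation}\label{eq:virtual}
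\E_x\|Df^j(x_j)^*\xi\|^{-2\gamma}\leq C\theta^j
\end{equation}
for all $j$, all $x$ and all unit covectors $\xi$ at $x$. This is virtual expansion in the sense of \cite{Tsu23}.

\begin{proposition}\label{prop:virtual}
The set $\cX\cap\cE^\infty$ is dense in $\cE^\infty$.
\end{proposition}

\begin{proof}
Fix $q\geq2$ and take $\epsilon=r^q$. By \eqref{eq:size}, $f_\omega\to f$ in $C^q$ as $r\to0$. We still have $\log R=o(n)$.

If the resampled chain starts with law $\mu$, then the flag is uniform and independent of $A_{n-1}$, given the base point. If it starts with a law at most $R\mu$, then \eqref{eq:average} and Jensen's inequality give
\[
\bE|\sigma(A_{n-1},F)-s(A_{n-1})|\leq c_0^{-1}\log(C_0R)=o(n).
\]
Also $s_d(A_{n-1})\geq\frac{n-1}{d}\log(1/\kappa)$, because of the Jacobian. Using \eqref{eq:density} for the first step, we get
\[
\inf_z\bE_z\,\sigma_d(A_n,F)\geq\frac nd\log(1/\kappa)-o(n).
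\]
Proposition~\ref{prop:quench} now gives $\omega$ with $f_\omega\in\cX$.
\end{proof}

\section{Removing zero exponents}\label{sec:zero}

This section proves the following statement. Its special case $\beta=e_k$ says that no exponent is locally constant.

\begin{theorem}\label{thm:nonconstant}
Suppose that $\beta\in\R^d$ is not a multiple of $(1,\dots,1)$. Then $\beta\cdot\Lambda$ is not constant on any nonempty open subset of $\cG$.
\end{theorem}

We argue by contradiction. Suppose that $\beta\cdot\Lambda$ is constant on a neighborhood $\cV$ of some $f\in\cG$. We shrink $\cV$ so that Lemmas~\ref{lem:gaps} and~\ref{lem:returns} hold on it. In this section $\sigma$, $\Sigma$ and $H$ stand for their inner products with $\beta$. The objects $H$ and $\nu$ are those of Lemma~\ref{lem:limit} for $f$.

Fix a cube $U$ in a chart that sends $m$ to Lebesgue measure, and use the chart to identify the tangent spaces over $U$ with $\R^d$. For $z=(y,F)$ over $U$ and $K\in\SL(d,\R)$, put
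\[
\Theta_z(K)=\sigma(K,F)+H(y,KF,F),\qquad
\Psi(K)=\int\Theta_z(K)\,d\nu(z).
\]
Here $\sigma$ is computed with the Riemannian metric at $y$, and we set $\Theta_z=0$ when $y\notin U$. The number $\Theta_z(K)$ measures the long-term effect of inserting the matrix $K$ once into the backward cocycle.

Clearly $\Theta_z(I)=0$. If $T\in\SL(d,\R)$ preserves $F$ and acts on $F_k/F_{k-1}$ by the scalar $T_k$, then \eqref{eq:cocycle} gives
\begin{equation}\label{eq:borel}
\Theta_z(KT)=\Theta_z(K)-\sum_k\beta_k\log|T_k| .
\end{equation}

\subsection{A null Lagrangian}

\begin{lemma}\label{lem:null}
Let $h$ be a smooth volume preserving diffeomorphism of $\R^d$, supported in $B$ and sufficiently $C^1$ close to the identity. Then
\[
\int_B\Psi(Dh(u))\,du=0 .
\]
\end{lemma}

\begin{proof}
Fix integers $l<n$ and a number $0<\tau<1/4$. In this proof $n$ is independent of $r$. The notation $o(1)$ refers to $r\to0$, and the constants do not depend on $l,n,\tau$.

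Divide $U$ into cubes of side $r$. In each cube choose a center independently and uniformly among the points at distance at least $\tau r$ from its boundary. Insert a copy of $h$ rescaled to the ball of radius $\tau r$ about this center. Call the resulting diffeomorphism $h_\omega$. For small $r$, the map $g=f\circ h_\omega^{-1}$ lies in $\cV$ for every choice of centers.

Run the chain of $g$ from $z_0=(x_0,F(x_0))$, where $x_0$ has law $m$ and $F(\cdot)$ is a measurable section. The $j$-th step consists of a step of the chain of $f$, to a point $z_j^-=(y_j,F_j^-)$, followed by the action of $h_\omega$. Put $K_j=Dh_\omega(y_j)$. For each $\omega$, all the points $x_j$ and $y_j$ have law $m$.

\emph{Step 1: telescoping.} Let $\Xi_j=\sigma(A_j,F(x_0))+\Sigma_f^{n-j}(z_j)$. We have $\beta\cdot\Lambda(g)=\beta\cdot\Lambda(f)$. So parts (1) and (3) of Lemma~\ref{lem:gaps}, applied to both maps, give $|\E(\Xi_n-\Xi_0)|\leq C$. On the other hand, the Markov property for $f$ gives
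\[
\E(\Xi_j-\Xi_{j-1})
=\E\bigl[\sigma(K_j,F_j^-)+\Sigma_f^{n-j}(z_j)-\Sigma_f^{n-j}(z_j^-)\bigr].
\]
Since $\dist(x_j,y_j)\leq Cr$ and $\Sigma_f^{n-j}$ is continuous, Lemma~\ref{lem:limit}(1) shows that this equals $\E\,\Theta_{z_j^-}(K_j)+O(\theta^{n-j})+o(1)$. Therefore
\begin{equation}\label{eq:telescope}
\Bigl|\sum_{j=1}^n\E\,\Theta_{z_j^-}(K_j)\Bigr|\leq C+o(1).
\end{equation}
From now on expectations also include the choice of centers.

\emph{Step 2: the law of $K_j$.} By Lemma~\ref{lem:returns} and stationarity, the probability that $y_j$ lies in a cube visited before is $o(1)$. If the cube is new, its center $c$ is independent of the past. The vector $(y_j-c)/(\tau r)$ then has conditional density at most
\[
p=\bigl(\tau/(1-2\tau)\bigr)^d .
\]
This density equals $p$ on all of $B$, unless $y_j$ is within $2\tau r$ of the boundary of its cube. The latter event has probability $O(\tau)$. Put $\Gamma(z)=\int_B\Theta_z(Dh(u))\,du$. Since $\Theta_z(I)=0$, we obtain
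\[
\E\,\Theta_{z_j^-}(K_j)=p\,\E\,\Gamma(z_j^-)+O(p\tau)+o(1).
\]

\emph{Step 3: the law of $z_j^-$.} Let $j\geq l$. The support of $h_\omega$ has measure $O(\tau^d)$. So, outside an event of probability $O(l\tau^d)$, the point $z_j^-$ is obtained from $z_{j-l}$ by $l$ steps of the chain of $f$. The law of $z_{j-l}$ projects to $m$. The function $\Gamma$ is bounded, and continuous outside the $\nu$-null set lying over $\partial U$. By Lemma~\ref{lem:limit}(2), there are numbers $\delta_l\to0$, depending only on $f$ and $\Gamma$, such that
\[
\Bigl|\E\,\Gamma(z_j^-)-\int\Gamma\,d\nu\Bigr|\leq\delta_l+Cl\tau^d .
\]

Insert these estimates in \eqref{eq:telescope}, divide by $pn$, and let $r\to0$. We get
\[
\Bigl|\int\Gamma\,d\nu\Bigr|
\leq C\Bigl(\delta_l+l\tau^d+\tau+\frac ln+\frac1{pn}\Bigr).
\]
Let $n\to\infty$, then $\tau\to0$, and then $l\to\infty$. Thus $\int\Gamma\,d\nu=0$, which is the assertion.
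\end{proof}

We now smooth $\Psi$. Choose a smooth probability density $\varphi$ on $\SL(d,\R)$, supported very near $I$. Put
\[
\tilde\Theta_z(K)=\int\Theta_z(K'K)\varphi(K')\,dK',\qquad
\tilde\Psi=\int\tilde\Theta_z\,d\nu(z).
\]
These functions are smooth, with derivatives locally bounded uniformly in $z$. For $z$ over $U$, the function $\tilde\Theta_z$ still satisfies \eqref{eq:borel}. Let $\fg=\mathfrak{sl}(d,\R)$ act on functions by $X\phi(K)=\frac{d}{dt}\phi(Ke^{tX})|_{t=0}$. This action extends to the enveloping algebra $U(\fg)$, and products below are taken in $U(\fg)$.

\begin{lemma}\label{lem:rankone}
There is a connected neighborhood of $I$ on which $X^2\tilde\Psi=0$ for every nilpotent matrix $X$ of rank one.
\end{lemma}

\begin{proof}
Let $K$ be near $I$, and let $h$ be volume preserving, $C^1$ close to the identity and supported in $\frac12B$. Apply Lemma~\ref{lem:null} to $\eta_K\circ h$ and to $\eta_K$, and subtract. This gives
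\[
\int_{\frac12B}\bigl[\Psi(K\,Dh(u))-\Psi(K)\bigr]\,du=0 .
\]
The same identity holds for $\tilde\Psi$, with $K$ in a smaller neighborhood.

Take for $h$ the time-$t$ map of a divergence free field $Y$ supported in $\frac12B$. Then
\[
Dh=\exp\Bigl(t\,DY+\frac{t^2}{2}(Y\cdot\nabla)DY+O(t^3)\Bigr).
\]
We have $\int(Y\cdot\nabla)DY\,du=0$, since $\dv Y=0$. The vanishing of the coefficient of $t^2$ therefore reads
\[
\int\bigl(DY(u)^2\,\tilde\Psi\bigr)(K)\,du=0 .
\]

Write $X=v\otimes\xi$ with $\xi(v)=0$, and choose $w$ with $\xi(w)=1$. Let $\rho\neq0$ be smooth and supported in $\frac12B$, and put
\[
\chi(u)=-\delta^2\rho(u)\sin(\xi(u)/\delta),\qquad
Y=(\partial_w\chi)v-(\partial_v\chi)w .
\]
Then $\dv Y=0$ and $DY=\rho\sin(\xi/\delta)X+O(\delta)$. Letting $\delta\to0$ gives $X^2\tilde\Psi(K)=0$.
\end{proof}

\subsection{The center of the enveloping algebra}
We use three classical facts \cite[Chapters III and V]{Kna02}. The first is the Poincar\'e--Birkhoff--Witt theorem. The second is Weyl's theorem that finite dimensional $\fg$-modules are completely reducible.

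The third is Harish-Chandra's description of the center of $U(\fg)$. Let $\mathfrak h$ and $\mathfrak n$ be the diagonal and the strictly upper triangular subalgebras. Identify $\mathfrak h^*$ with $\{\zeta\in\R^d:\sum\zeta_k=0\}$, and put $\varrho_k=(d+1)/2-k$. For every symmetric polynomial $P$ there is a central element $\Omega\in U(\fg)$ that is congruent modulo $U(\fg)\mathfrak n$ to the polynomial $\zeta\mapsto P(\zeta+\varrho)$, regarded as an element of $U(\mathfrak h)$.

\begin{proof}[Proof of Theorem~\ref{thm:nonconstant}]
Let $V=U(\fg)\tilde\Psi$, a space of functions on the neighborhood given by Lemma~\ref{lem:rankone}. The algebra $\fg$ has a basis $X_1,X_2,\dots$ of nilpotent matrices of rank one. Modulo terms of lower degree, a monomial in this basis with a repeated factor equals one that ends in some $X_i^2$, and the latter annihilates $\tilde\Psi$. By induction on the degree, $V$ is spanned by the images of $\tilde\Psi$ under ordered monomials without repetition. So $V$ is finite dimensional. By Weyl's theorem, $V$ is the direct sum of $\fg V$ and the space of invariant vectors. In particular,
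\begin{equation}\label{eq:noconstant}
\text{$\fg V$ contains no nonzero constant function.}
\end{equation}

Subtracting a multiple of $(1,\dots,1)$ from $\beta$ does not change \eqref{eq:borel}. Call the resulting vector with zero sum $\beta'$. For $2\leq j\leq d$, let $\Omega_j$ be the central element that corresponds to
\[
P(\zeta)=\sum_k\zeta_k^j-\sum_k\varrho_k^j .
\]
Since $P(\varrho)=0$, the element $\Omega_j$ has no constant term. Hence $\Omega_j\tilde\Psi\in\fg V$.

Let $z=(y,F)$ lie over $U$, and suppose first that $F$ is the standard flag. By \eqref{eq:borel}, $\mathfrak n$ annihilates $\tilde\Theta_z$, and each $X\in\mathfrak h$ sends $\tilde\Theta_z$ to the constant $-\sum\beta'_kX_{kk}$. So only the linear part of $\zeta\mapsto P(\zeta+\varrho)$ contributes, and
\[
\Omega_j\tilde\Theta_z=-j\sum_k\beta'_k\varrho_k^{\,j-1}.
\]
The same formula holds for any flag $F$, because $\Omega_j$ is invariant under conjugation. Integrating in $z$, we find that $\Omega_j\tilde\Psi$ is $m(U)$ times this constant.

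By \eqref{eq:noconstant} the constant is zero. Thus $\sum_k\beta'_k\varrho_k^{\,i}=0$ for $0\leq i\leq d-1$. The $\varrho_k$ are distinct, so the Vandermonde determinant gives $\beta'=0$. This contradicts the hypothesis on $\beta$.
\end{proof}

\section{Ergodicity and equidistribution}\label{sec:ergodic}

\subsection{A Lasota--Yorke inequality}
Fix $\gamma\in(0,\frac12)$. For real functions $u$, let $\|u\|$ be the $L^2$ norm and put
\[
[u]^2=\iint\frac{|u(x)-u(y)|^2}{\dist(x,y)^{d+2\gamma}}\,dm(x)\,dm(y).
\]
The Sobolev space $H^\gamma$ has norm $\|u\|_\gamma=[u]+\|u\|$. It embeds compactly in $L^2$, and continuously in $L^p$ for some $p>2$ \cite{DPV12}. Consequently,
\begin{equation}\label{eq:small}
[1_E]\leq C\,m(E)^{1/2}\quad\Longrightarrow\quad m(E)=0\ \text{ or }\ m(E)\geq c,
\end{equation}
where $c>0$ depends on $C$.

We use three elementary estimates. First,
\begin{equation}\label{eq:mult}
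[\rho u]\leq\sup|\rho|\,[u]+C\Lip(\rho)\|u\| .
\end{equation}
Second, if the $\rho_a$ are finitely many Lipschitz functions with $\sum\rho_a^2=1$, then
\begin{equation}\label{eq:IMS}
\sum_a[\rho_au]^2=[u]^2+O(\|u\|^2).
\end{equation}
Indeed, the numerators of the two integrands differ by $u(x)u(y)\sum_a(\rho_a(x)-\rho_a(y))^2$. Third, let $u$ be supported in a fixed compact subset of the domain of a $2$-bi-Lipschitz chart $\psi$. Then, up to terms $O(\|u\|^2)$, the quantity $[u]^2$ is comparable to $\int|\xi|^{2\gamma}|\widehat{u\circ\psi^{-1}}(\xi)|^2d\xi$, with factors that depend only on $M$ and $\gamma$.

The next lemma is a version of Tsujii's estimate \cite{Tsu23}, and the Cauchy--Schwarz step is his. We include a proof because we need part (1), whose constant is uniform on a $C^1$ neighborhood.

\begin{lemma}\label{lem:LY}
Let $f\in\cX$, and let $\gamma$ satisfy \eqref{eq:virtual}. There are an integer $N$, a neighborhood $\cW\subset\cE^1$ of $f^N$ and a constant $C$ such that the following hold for $G\in\cW$ and $u\in H^\gamma$.
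\begin{enumerate}
\item If $u=v\circ G$, then $[v]\leq\frac12[u]+C\|u\|$.
\item If $G$ is $C^2$, then $[\cL_Gu]\leq\frac12[u]+C_G\|u\|$, where $C_G$ is bounded on $C^2$ bounded sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be large, and let $\vartheta$ be the right hand side of \eqref{eq:virtual} for $j=N$. Take smooth functions $\rho_a$ with $\sum\rho_a^2=1$, supported in small balls $U_a$ with centers $x_a$. Let $\psi_a:U_a\to T_{x_a}M$ be normal coordinates.

For each inverse branch $w$ of $G$ on $U_a$, let $A_w$ be the derivative at $x_a$ of the corresponding branch of $f^N$. Put $p_w=|\det A_w|$, so that $\sum_wp_w=1$. If the balls and $\cW$ are small, then $\psi_w=A_w\circ\psi_a\circ G$ is a $2$-bi-Lipschitz chart on $w(U_a)$. Define
\[
u_w=(\rho_a\circ G)\,1_{w(U_a)}\,u,\qquad
\cL_au=\sum_wp_w\,u_w\circ w .
\]

Let $\hat u_w$ be the Fourier transform of $u_w\circ\psi_w^{-1}$, and let $\xi_w=(A_w^*)^{-1}\xi$. In the chart $\psi_a$, the Fourier transform of $\cL_au$ at $\xi$ is $\sum_w\hat u_w(\xi_w)$. By the Cauchy--Schwarz inequality and \eqref{eq:virtual},
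\[
|\xi|^{2\gamma}\Bigl|\sum_w\hat u_w(\xi_w)\Bigr|^2
\leq\vartheta\sum_wp_w^{-1}|\xi_w|^{2\gamma}|\hat u_w(\xi_w)|^2 .
\]
Integrate, using $d\xi=p_w\,d\xi_w$, and sum over $a$. Applying \eqref{eq:IMS} to the functions $(\rho_a\circ G)1_{w(U_a)}$, we obtain
\[
\sum_a[\cL_au]^2\leq C_1\vartheta[u]^2+C\|u\|^2 .
\]
Here $C_1$ depends only on $M$ and $\gamma$, and $C$ is uniform on $\cW$. We fix $N$ so that $C_1\vartheta<1/100$.

If $u=v\circ G$, then $\cL_au=\rho_av$, and (1) follows from \eqref{eq:IMS}. In general,
\[
\rho_a\cL_Gu-\cL_au=\sum_w(Jw-p_w)\,u_w\circ w .
\]
Let $\delta=\max\sup|Jw-p_w|$. By \eqref{eq:mult} and \eqref{eq:IMS}, the squared seminorms of these differences add up to at most $C_2\delta^2[u]^2+C_G^2\|u\|^2$. The constant $C_2$ depends on $f^N$, but not on the size of the balls. We can make $\delta$ as small as we wish by shrinking the balls and $\cW$, and (2) follows.
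\end{proof}

\subsection{The tail algebra}
Fix $f_0\in\cX$. Take $\gamma$, $N$ and $\cW$ from Lemma~\ref{lem:LY}, and a neighborhood $\cV\subset\cX$ of $f_0$ such that $g^N\in\cW$ for all $g\in\cV$. For $g\in\cV\cap\cE^2$, iterating part (2) gives
\begin{equation}\label{eq:LY}
[\cL_g^{jN}u]\leq2^{-j}[u]+2C_g\|u\| .
\end{equation}
Let $\cT_g$ be the tail $\sigma$-algebra. It consists, modulo null sets, of the sets $E$ that can be written as $E=g^{-n}(E_n)$ for every $n$. The map $g$ is \emph{exact} if $\cT_g$ is trivial.

\begin{lemma}\label{lem:tail}
There are constants $C,c$ and an integer $p$ with the following properties. For every $g\in\cV\cap\cE^2$, the algebra $\cT_g$ is finite and $g^{-1}$ permutes its atoms. Each atom $E$ satisfies
\[
[1_E]\leq C,\qquad m(E)\geq c,\qquad g^{-p}(E)=E .
\]
The number $\#(g)$ of atoms is upper semicontinuous in the $C^1$ topology. If $g_j\to g$ and $\#(g_j)=\#(g)$, then the atoms of $g_j$ converge in measure to those of $g$.
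\end{lemma}

\begin{proof}
Let $E\in\cT_g$ have positive measure. Then $\cL_g^n1_E=1_{E_n}$ and $m(E_n)=m(E)$. Approximate $1_E$ in $L^2$ by Lipschitz functions and apply \eqref{eq:LY}. We see that the distance from $1_{E_{jN}}$ to the $L^2$-compact set
\[
\{u:\|u\|\leq2m(E)^{1/2},\ [u]\leq5C_g\,m(E)^{1/2}\}
\]
tends to zero. So a subsequence converges to an indicator $1_{E'}$ in this set, with $m(E')=m(E)$. By \eqref{eq:small}, $m(E)$ is bounded below in terms of $g$. Hence $\cT_g$ is finite.

The map $g^{-1}$ is an injective endomorphism of this finite algebra, so it permutes the atoms. If $E$ is an atom, then $E'$ is an atom in the same cycle. Hence the indicators of all atoms in that cycle lie in $H^\gamma$.

Apply Lemma~\ref{lem:LY}(1) with $v$ the indicator of largest seminorm in the cycle. This gives $[1_E]\leq2C\,m(E)^{1/2}$, with $C$ independent of $g$. By \eqref{eq:small}, $m(E)\geq c$ uniformly, and we may take $p=\lfloor1/c\rfloor!$.

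Let $g_j\to g$ in $C^1$. By compactness, along a subsequence the partitions into atoms converge in measure to a partition whose elements have measure at least $c$. These elements are $g^p$-invariant, so they belong to $\cT_g$. The last two assertions follow.
\end{proof}

\begin{proposition}\label{prop:exact}
Exact maps are $C^\infty$ dense in $\cV\cap\cE^\infty$.
\end{proposition}

\begin{proof}
In a given nonempty $C^\infty$ open subset of $\cV\cap\cE^\infty$, choose $f$ with $\#(f)$ minimal. We show that $\#(f)=1$. By Lemma~\ref{lem:tail}, smooth maps $g$ close to $f$ have the same number of atoms, and these are close to the atoms of $f$. Fix a multiple $n=jN$ of $p$ with $2^{-j}\leq(1-\kappa)/2$.

Let $y$ be a point such that $y,f(y),\dots,f^n(y)$ are distinct. Choose a ball $D'$ about $y$ on which $f^n$ is injective, and such that $f(D'),\dots,f^n(D')$ are disjoint. Take a smooth function $\chi_0:M\to[0,1]$ that vanishes on a smaller ball $D$ about $y$ and equals one outside $D'$. Put $\chi=\prod_{i=0}^{n-1}\chi_0\circ f^i$.

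For any $x$, there is at most one $i\in\{1,\dots,n\}$ for which $f^{-i}(x)$ meets $D'$, and then the intersection is a single point. So the backward chain from $x$ avoids $D'$ at times $1,\dots,n$ with probability at least $1-\kappa$. Hence
\[
\cL_f^n\chi\geq1-\kappa .
\]

Let $h_t$ be the flow of a divergence free field supported in $D$, and let $g=f\circ h_t$ with $t$ small. Let $E$ be an atom of $f$, let $E_t$ be the nearby atom of $g$, and let $u$ be the indicator of $E\triangle E_t$. Where $\chi\neq0$ we have $g^n=f^n$, and so $\chi u=\chi\cdot(u\circ f^n)$. Therefore
\[
u=\frac{\cL_f^n(\chi u)}{\cL_f^n\chi}.
\]
By \eqref{eq:mult} and \eqref{eq:LY}, this gives $[u]\leq\frac12[u]+C\|u\|$, with $C$ independent of $t$. We know that $[u]$ is finite, and that $\|u\|\to0$ as $t\to0$. By \eqref{eq:small}, $u=0$ for small $t$.

Thus $f$ and $f\circ h_t$ have the same atoms, and the inverses of both maps permute them. It follows that $h_t^{-1}$ permutes the atoms. For small $t$ it must fix each of them. Divergence free fields supported in $D$ include fields that are locally constant in a volume preserving chart, in any direction. So the indicator of each atom is almost everywhere constant on $D$. In other words, a neighborhood of $y$ lies in a single atom, modulo a null set.

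Now let $x\in M$ be arbitrary. At most one preimage of $x$ is periodic. Choose a non-periodic preimage $x'$ and a point $y\in f^{-n}(x')$. Then $y,\dots,f^n(y)$ are distinct. Applying $f^{n+1}$, we see that a neighborhood of $x$ lies in a single atom. Since $M$ is connected, there is only one atom.
\end{proof}

\subsection{Equidistribution of preimages}
We need decay of correlations for arbitrary sequences of nearby maps. This is a simple instance of spectral stability, as in \cite{KL99}.

\begin{lemma}\label{lem:decay}
Let $f\in\cX\cap\cE^2$ be exact. There are $C,\theta$ and a $C^2$ neighborhood of $f$ such that, for all $g_1,\dots,g_n$ in the neighborhood and all $u\in H^\gamma$ with zero mean,
\[
\|\cL_{g_n}\cdots\cL_{g_1}u\|\leq C\theta^n\|u\|_\gamma .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:LY}(2), any product $P$ of $jN$ such operators satisfies
\[
\|Pu\|_\gamma\leq2^{-j}\|u\|_\gamma+C_1\|u\|,\qquad\|Pu\|_\gamma\leq C_1\|u\|_\gamma,
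\]
with $C_1$ independent of $j$. Fix $j$ with $2^{-j}C_1\leq1/4$.

Exactness and the reverse martingale theorem give $\|\cL_f^nu\|\to0$ for $u$ of zero mean. The convergence is uniform on the unit ball of $H^\gamma$, which is compact in $L^2$. Also $g\mapsto\cL_g$ is strongly continuous on $L^2$. So there are $l$ and a smaller neighborhood such that any product $P'$ of $lN$ operators satisfies $\|P'u\|\leq\|u\|_\gamma/(4C_1)$ for $u$ of zero mean. Then $\|PP'u\|_\gamma\leq\frac12\|u\|_\gamma$. Iterate, and use that transfer operators do not increase the $L^2$ norm.
\end{proof}

\begin{proposition}\label{prop:equi}
Let $\phi$ be Lipschitz with zero mean, and let $\delta>0$. The set of maps $g$ with $\sup|\cL_g^N\phi|<\delta$ for some $N$ is open in $\cE^1$, and its intersection with $\cE^\infty$ is dense in $\cE^\infty$.
\end{proposition}

\begin{proof}
Openness is clear. By Propositions~\ref{prop:virtual} and~\ref{prop:exact}, it suffices to approximate an exact map $f\in\cX\cap\cE^\infty$. Use the perturbations of Section~\ref{sec:random} with $\epsilon=r^q$, where $q\geq2$ is arbitrary. Then $f_\omega\to f$ in $C^q$ as $r\to0$.

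The function $x\mapsto\bE_x\phi(x_{n-1})$ is an average of products of $n-1$ operators $\cL_{f_\omega}$ applied to $\phi$. By Lemma~\ref{lem:decay}, its $L^2$ norm is at most $C\theta^n$. Using \eqref{eq:density} for the first step, we get
\[
\sup_z|\bE_z\phi(x_n)|\leq CR\theta^n .
\]
This tends to zero, since $\log R=o(n)$. Apply Proposition~\ref{prop:quench} to $\phi$ and to $-\phi$.
\end{proof}

\section{Proofs of the main results}

\subsection{Smoothing}
To pass from $\cE^\infty$ to $\cE^1$ we need an analogue of Avila's regularization theorem \cite{Avi10}. That theorem concerns maps that preserve volume locally, so it does not apply directly.

\begin{lemma}\label{lem:smooth}
The set $\cE^\infty$ is dense in $\cE^1$.
\end{lemma}

\begin{proof}
Let $f\in\cE^1$. Embed $M$ in a Euclidean space. Using a partition of unity, mollify $f$ in charts at scale $\delta$ with an even kernel, and project back to $M$. Since $Df$ is uniformly continuous, the resulting smooth maps $f_\delta$ converge to $f$ in $C^1$ and satisfy
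\[
\dist_{C^0}(f_\delta,f)=o(\delta),\qquad\|f_\delta\|_{C^2}=o(1/\delta).
\]
Write $(f_\delta)_*m=(1+e)m$. Then $e$ is smooth, $\|e\|_{C^0}=o(1)$ and $\|e\|_{C^1}=o(1/\delta)$.

Let $f^{(t)}$, $0\leq t\leq1$, be the projection to $M$ of the linear homotopy from $f$ to $f_\delta$. Differentiating $\int\phi\circ f^{(t)}dm$ in $t$ shows that $e=-\dv V$ in the weak sense, where
\[
V(x)=\int_0^1\sum_{f^{(t)}(y)=x}\frac{\partial_tf^{(t)}(y)}{Jf^{(t)}(y)}\,dt .
\]
The field $V$ is continuous and $\|V\|_{C^0}=o(\delta)$.

Let $P_t$ be the heat semigroup of the Hodge Laplacian, acting on functions and on vector fields identified with $1$-forms. It commutes with $\nabla$ and $\dv$. For $t\leq1$ it is bounded on $C^0$, and it maps $C^0$ to $C^1$ with norm at most $Ct^{-1/2}$. The smooth field
\[
Y=P_{\delta^2}V+\int_0^{\delta^2}P_t\nabla e\,dt
\]
therefore satisfies $\dv Y=-e$, $\|Y\|_{C^0}=o(\delta)$ and $\|Y\|_{C^1}=o(1)$.

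Following Moser \cite{Mos65}, put $X_t=-Y/(1+(1-t)e)$. The time-one map $h$ of this field sends $(1+e)m$ to $m$. Moreover,
\[
\|X_t\|_{C^1}\leq C\bigl(\|Y\|_{C^1}+\|Y\|_{C^0}\|e\|_{C^1}\bigr)=o(1).
\]
So $h\circ f_\delta$ belongs to $\cE^\infty$ and tends to $f$ in $C^1$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
By Propositions~\ref{prop:virtual} and~\ref{prop:exact}, the exact maps in $\cX\cap\cE^\infty$ are dense in $\cE^\infty$. By Lemma~\ref{lem:smooth} they are dense in $\cE^1$. By Lemma~\ref{lem:tail}, each of them has a $C^1$ neighborhood in $\cX$ in which every $C^2$ map is exact. Take the union of these neighborhoods. Exponential mixing follows from Lemma~\ref{lem:decay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
Both $\cE^1$ and $\cE^\infty$ are Baire spaces. Intersect the sets of Proposition~\ref{prop:equi} over $\delta=1/j$ and over a countable family of Lipschitz functions that is dense among continuous functions of zero mean. The result is residual in $\cE^\infty$, and by Lemma~\ref{lem:smooth} also in $\cE^1$. Its elements satisfy \eqref{eq:equi}, because $\cL$ does not increase the supremum norm.

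Collective expansion implies $\Lambda_1>0$, by Lemma~\ref{lem:drift}. Conversely, suppose that $f$ satisfies \eqref{eq:equi} and $\Lambda_1(f)>0$. Choose $n$ such that $\phi=\log\m(Df^n)$ has positive integral. The conorm is supermultiplicative, so
\[
\E_x\log\m(Df^{jn}(x_{jn}))\geq\sum_{i=1}^j\cL^{in}\phi(x).
\]
For large $j$, the right hand side is positive for every $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The collectively hyperbolic maps form an open subset of $\cG$, so $\Lambda$ is continuous on it by Lemma~\ref{lem:gaps}. Since $Z$ is compact and connected, each $\Sigma^n_k$ has constant sign, and the defining inequalities hold with a uniform margin on a neighborhood. Also $\Sigma^n_d>0$, because $\sum_k\Sigma_k^n>0$. The bounds on the exponents now follow from Lemma~\ref{lem:drift}(1).

It remains to prove density. By Lemma~\ref{lem:smooth} and Proposition~\ref{prop:gaps}, $\cG$ is open and dense in $\cE^1$. By continuity and Theorem~\ref{thm:nonconstant}, so is the set
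\[
\cG'=\{f\in\cG:\Lambda_k(f)\neq0\text{ for every }k\}.
\]
By Theorem~\ref{thm:equi}, the maps $f\in\cG'$ that satisfy \eqref{eq:equi} are dense. We show that every such $f$ is collectively hyperbolic.

Put $\phi_n(x)=\E_xs(A_n)$, a continuous function with values in $\R^d$. By Lemma~\ref{lem:gaps}(1) and the additivity of $\Sigma$,
\[
\Bigl|\Sigma^{jn}(x,F)-\sum_{i=0}^{j-1}\cL^{in}\phi_n(x)\Bigr|\leq Cj,
\]
with $C$ independent of $n$. By \eqref{eq:equi} and Lemma~\ref{lem:gaps}(3),
\[
\limsup_{j\to\infty}\ \sup_{z\in Z}\Bigl|\frac{\Sigma^{jn}(z)}{jn}-\Lambda(f)\Bigr|\leq\frac Cn .
\]
The entries of $\Lambda(f)$ are nonzero, and they are strictly increasing by Lemma~\ref{lem:drift}(1). If we take first $n$ and then $j$ large, the same is true of $\Sigma^{jn}(z)$ for every $z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
Intersect the open and dense sets of Theorems~\ref{thm:main} and~\ref{thm:mixing}. A collectively hyperbolic map has either $\Sigma_1^n>0$ everywhere or $\Sigma_1^n<0$ everywhere. By Lemma~\ref{lem:drift}, it is collectively expanding in the first case, and $\lambda_1<0$ almost everywhere in the second.

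Finally, $\Lambda_1=\sup_n\frac1n\int\log\m(Df^n)\,dm$ is lower semicontinuous. So the set $\{\Lambda_1>0\}$ is open, and the last assertion follows from Theorem~\ref{thm:equi}.
\end{proof}

\end{document}
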